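\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\usepackage[margin=1in]{geometry}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Ad}{\mathbb{A}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\fa}{\mathfrak{a}}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\hgt}{ht}

\begin{document}
\title{The worst approximable numbers over imaginary quadratic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study approximation of complex numbers by elements of an imaginary quadratic field $K$ of large discriminant $-D$, measuring a fraction by the norm of its denominator ideal. For almost all prime $D$, we show that every number with approximation constant at least $\epsilon\sqrt D$ lies on a $K$-rational circle without rational points, and we find its constant asymptotically. In particular the Hurwitz constant of $K$ is asymptotic to $\sqrt{D/(4\ell_1\ell_2)}$, where $\ell_1,\ell_2$ are the two least prime quadratic non-residues modulo $D$. For almost all fundamental discriminants it is $o(\sqrt D)$.

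These results follow from a rigidity theorem for orbits of the class group in the space of four-dimensional lattices: for generic $K$, a bounded orbit comes from a quaternion division algebra.
\end{abstract}
\maketitle

\section*{Introduction}

The theorems of Hurwitz and Markov identify the real numbers that are hardest to approximate by rationals. We consider the same problem over an imaginary quadratic field $K$, with discriminant $-D$ and ring of integers $\mc O$. Let $N(a,b)$ be the norm of the ideal generated by $a$ and $b$. For $\xi=a/b\in K$, let $h(\xi)=|b|^2/N(a,b)$, the norm of the denominator ideal of $\xi$. The \textit{approximation constant} of $z\in\CC\setminus K$ and the \textit{Hurwitz constant} of $K$ are
$$
c_K(z)=\liminf_{h(\xi)\to\infty}h(\xi)|z-\xi|,\qquad C_K=\sup_z c_K(z).
$$
The number $z$ is \textit{badly approximable} if $c_K(z)>0$. When the class number is one, $C_K$ is the classical best constant in $|z-a/b|\leq C/|b|^2$. For larger class numbers several normalizations are in use. Ours comes from the Weil height and treats all cusps of $SL_2(\mc O)$ alike, and all our results refer to it.

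Hurwitz constants have been computed for a few small fields (see \cite{Vu} for references), and the geometry of numbers gives $C_K\leq\sqrt{D/8}$ in general. We know of no earlier asymptotic formula for an infinite family of fields.

Hines \cite{Hi1}, extending \cite{BG}, showed that entire circles are badly approximable over $K$. These are the zero sets $Z(H)$ of anisotropic indefinite binary Hermitian forms $H$, and they correspond to compact geodesic surfaces in the Bianchi orbifold. He asked whether, quadratic irrationals aside, these circles account for all badly approximable algebraic numbers.

Our first aim is to show that, in large discriminant, the circles account for \textit{all} numbers whose constant has the largest possible order of magnitude. Write $n(H)=-D\det H$ for the discriminant of an integer-valued form $H$. We prove the following.
\begin{itemize}
\item \textbf{(Theorem \ref{thm:circles}, Theorem \ref{thm:primes})} There is a set of density one in the primes $D\equiv3\bmod4$ with this property. For every $\epsilon>0$ and all large $D$ in the set, each $z$ with $c_K(z)\geq\epsilon\sqrt D$ lies on the circle of a primitive anisotropic form $H$, and
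$$
c_K(z)=(1+o(1))\sqrt{\frac{D}{4n(H)}}.
$$
\item \textbf{(Corollary \ref{cor:hurwitz})} Let $\ell_1<\ell_2$ be the two least prime quadratic non-residues modulo $D$. Along a set of density one in these primes,
$$
C_K\sim\sqrt{\frac{D}{4\ell_1\ell_2}}.
$$
\item \textbf{(Corollary \ref{cor:all})} Along a set of density one in all imaginary quadratic fields, $C_K=o(\sqrt D)$.
\item \textbf{(Corollary \ref{cor:algebraic})} For almost all prime $D$, the Hurwitz constant is asymptotically attained by algebraic numbers of arbitrarily large degree, while all numbers of odd degree over $K$ have constant $o(\sqrt D)$.
\end{itemize}

Our second aim is the statement about lattices from which these follow.
\begin{itemize}
\item \textbf{(Theorem \ref{thm:rigid}, Corollary \ref{cor:hermite})} For generic $K$, an $\mc O$-lattice $\Lambda\subseteq\CC^2$ whose twists $\fa\Lambda$ all lie in a fixed compact set of the space of lattices carries a small anisotropic Hermitian form. As a result, the projective Hermite constant of $K$ is asymptotic to $\sqrt{D/\ell_1}$ for almost all prime $D$.
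\end{itemize}

The twists form an orbit of a two-dimensional torus in $GL_4$. The plan of studying bounded class group orbits through a separation estimate and rigidity is that of \cite{ELMV}, where the tori are maximal. Ours is not, and the measure classification used there does not apply. We use infinitely many split primes instead. The idea of playing polynomially many returns against an arithmetic restriction is due to Bourgain and Lindenstrauss \cite{BL}, \cite{Li}. Einsiedler and Lindenstrauss \cite{EL} run such an argument conditionally to obtain unipotent invariance for forms of $SL_2^k$, and Proposition \ref{prop:dichotomy} is a variant of their method. In $GL_4$ the returns need not commute. The main work here is to classify the algebras they generate, and then to pass from a limit of orbits to the orbits themselves.

We do not settle the question of Hines for any fixed field. Our results are also ineffective, and they leave out a set of fields of density zero. It would be interesting to know whether that set can be removed from Theorem \ref{thm:primes}.

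\section*{Hermitian forms and deep lattices}

A binary Hermitian form
$$
H(a,b)=A|a|^2-B\bar ab-\overline Ba\bar b+C|b|^2
$$
is \textit{integer-valued} if $H(\mc O^2)\subseteq\Z$, that is, if $A,C\in\Z$ and $\beta=B\sqrt{-D}\in\mc O$. It is \textit{primitive} if its values have no common factor. Its discriminant is
$$
n(H)=|\beta|^2-DAC\in\Z.
$$
The form is indefinite when $n(H)>0$, and we then write $Z(H)=\{z:H(z,1)=0\}$. It is anisotropic over $K$ exactly when $n(H)$ is not a norm from $K$, as one sees by completing the square.

The first lemma is the Liouville argument of \cite{Hi2}, with the constant made explicit.

\begin{lemma}\label{lem:liouville}
If $H$ is integer-valued and anisotropic, then $|H(a,b)|\geq N(a,b)$ for $(a,b)\in K^2\setminus\{0\}$. If moreover $z\in Z(H)$, then $c_K(z)\geq\sqrt{D/(4n(H))}$.
\end{lemma}
\begin{proof}
The numbers $|a|^2$, $|b|^2$, $\bar ab$ lie in $N(a,b)\mc O$, so $H(a,b)$ is a nonzero integer multiple of $N(a,b)$. The circle $Z(H)$ has radius $\sqrt{n(H)/D}/|A|$. Hence
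$$
1\leq h(\xi)|H(\xi,1)|\leq h(\xi)|z-\xi|\left(2\sqrt{n(H)/D}+|A||z-\xi|\right).\qedhere
$$
\end{proof}

Lengths in a four-dimensional Euclidean lattice will always be scaled so that the covolume is one. The lattice is \textit{$\epsilon$-thick} if $|v|^2\geq\epsilon$ for all its nonzero vectors. The \textit{size} of a nonzero rational quadratic form $\phi$ on it is $\sup|\phi(v)|/|v|^2$, where $\phi$ is first scaled to be integer-valued and primitive. An $\epsilon$-thick lattice has a basis of vectors of length $O_\epsilon(1)$, and in such a basis the forms of size at most $R$ belong to a finite list depending only on $\epsilon$ and $R$.

Let $\Lambda=g\mc O^2$ with $g\in SL_2(\CC)$. We say $\Lambda$ is \textit{$\epsilon$-deep} if $\fa\Lambda$ is $\epsilon$-thick for every fractional ideal $\fa$. Before scaling, $\fa\Lambda$ has covolume $(N\fa)^2D/4$. So $\Lambda$ is $\epsilon$-deep exactly when, in the standard norm of $\CC^2$,
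\begin{equation}\label{eq:deep}
|g(a,b)|^2\geq\tfrac12\epsilon\sqrt D\,N(a,b)\quad\text{for all }(a,b)\in K^2\setminus\{0\}.
\end{equation}
We regard Hermitian forms as quadratic forms on $\Lambda$. A primitive $H$ has size at least $\frac12\sqrt{|n(H)|}$, since the norm of a $2\times2$ Hermitian matrix is at least $\sqrt{|\det|}$.

The next lemma is a form of the Dani correspondence. Let
$$
\Lambda_{z,s}=\{(s(a-bz),b/s):a,b\in\mc O\},\qquad s\geq1.
$$

\begin{lemma}\label{lem:dani}
If $c_K(z)>\epsilon\sqrt D/4$, then $\Lambda_{z,s}$ is $\epsilon$-deep for all large $s$. As $s\to\infty$, the size on $\Lambda_{z,s}$ of a primitive form $H$ tends to $\frac12\sqrt{n(H)}$ if $H(z,1)=0$, and to infinity otherwise.
\end{lemma}
\begin{proof}
For $\xi=a/b$, the left side of \eqref{eq:deep} divided by $N(a,b)$ is
$$
h(\xi)\left(s^2|z-\xi|^2+s^{-2}\right)\geq2h(\xi)|z-\xi|.
$$
This is enough when $h(\xi)$ is large. The remaining $\xi$ stay away from $z$, so for them, and for $b=0$, the quotient tends to infinity uniformly. For the second claim, in the coordinates $(v_1,v_2)$ of $\CC^2$ we have
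$$
H=As^{-2}|v_1|^2+2\operatorname{Re}\left((Az-B)\bar v_1v_2\right)+s^2H(z,1)|v_2|^2.\qedhere
$$
\end{proof}

No lattice is $\epsilon$-thick with $\epsilon>\sqrt2$, Hermite's constant in dimension four. This gives the bound $C_K\leq\sqrt{D/8}$.

\begin{lemma}\label{lem:unique}
Fix $\epsilon$ and $R$, let $D$ be large, and let $\Lambda$ be $\epsilon$-deep. Every primitive Hermitian form of size at most $R$ on $\Lambda$ is anisotropic, and there is at most one up to sign.
\end{lemma}
\begin{proof}
As a quadratic form, $H$ belongs to a finite list. Suppose it is isotropic. If it is degenerate, its radical is a rational plane $Kv$. If not, it has a zero $v$ of bounded length, and $Kv$ is one of at most two totally isotropic planes through $v$. In both cases $Kv\cap\Lambda$ has bounded area. But $Kv\cap\Lambda=\fa^{-1}v$ for an ideal $\fa$ with $v\in\fa\Lambda$. Its area is $\sqrt D/2$ times the squared length of $v$ in $\fa\Lambda$, hence at least $\epsilon\sqrt D/2$. This is a contradiction.

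Suppose $H,H'$ are independent. The integral binary form $n(xH+x'H')$ in $x,x'$ has bounded coefficients. Its discriminant is congruent to $(\beta\bar\beta'-\bar\beta\beta')^2\equiv0$ modulo $D$, so it vanishes. Thus some nonzero combination of bounded size is degenerate, contrary to the first part.
\end{proof}

Let $\kappa$ be the absolute constant fixed in the appendix. Call a set $Q$ of primes \textit{heavy at $y$} if $Q\subseteq(y,y^\kappa]$ and $\sum_{q\in Q}1/q\geq3$. A set $S$ of primes is \textit{generic} if the following hold.
\begin{itemize}
\item[(G1)] For all large integers $y$ and all non-square integers $\Delta$ with $|\Delta|\leq y$, the set $\{q\in S:(\Delta/q)=-1\}$ has a subset heavy at $y$.
\item[(G2)] For any fixed non-squares $\Delta_1,\Delta_2$ and all large integers $y$, the set $\{q\in S:(\Delta_1/q)=(\Delta_2/q)=-1\}$ has a subset heavy at $y$.
\end{itemize}
Removing finitely many primes preserves genericity. A sequence of fields $K_i$ is \textit{generic} if there is a generic set $S$ such that each $q\in S$ splits in $K_i$ for all large $i$. Subsequences are then generic, and $D_i\to\infty$ by (G1).

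\begin{prop}\label{prop:generic}
A set of positive upper density, either among all imaginary quadratic fields or among those with $D$ prime, contains a generic sequence.
\end{prop}
\begin{proof}
This is proved in the appendix.
\end{proof}

\begin{theorem}\label{thm:rigid}
Let $K_i$ be a generic sequence, and let $\Lambda_i$ be $\epsilon$-deep lattices over $K_i$.
\begin{itemize}
\item[(a)] Along a subsequence, the $\Lambda_i$ carry primitive Hermitian forms of bounded size.
\item[(b)] If the $D_i$ are prime and $H_i$ are primitive Hermitian forms of bounded size on $\Lambda_i$, then the upper limit of their sizes is at most $1/\epsilon$.
\end{itemize}
\end{theorem}

The proof occupies the next four sections, in which $S$ is a generic set.

\section*{Bounded orbits in the adelic space of lattices}

Let $V=\Q^4$, $G=GL_4$, and $X=\R_{>0}\backslash G(\Ad)/G(\Q)$. We write $x\in X$ for the class of $g\in G(\Ad)$. To $g$ we attach the lattice
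$$
M=M(g)=\{v\in V:g_\ell v\in\Z_\ell^4\text{ for all primes }\ell\},
$$
with the length $|v|_g$ proportional to $|g_\infty v|$. Put $M_\ell=M\otimes\Z_\ell$. By Mahler's criterion, the set $X_\epsilon$ of points with $\epsilon$-thick lattice is compact. For each of its points we choose a \textit{reduced} representative in a fixed compact subset of $G(\R)\times G(\widehat\Z)$. For these, $M=\Z^4$ and $|\cdot|_g$ is comparable to the standard norm.

Let $\mathsf e=\operatorname{diag}(0,0,1,1)$ and $t_q=\operatorname{diag}(1,1,q^{-1},q^{-1})\in G(\Q_q)$. Let $T_S$ be the group generated by the $t_q$ with $q\in S$. Define
$$
\tau_q=g_q^{-1}\mathsf eg_q,\qquad W_q^+=\ker\tau_q,\qquad W_q^-=\operatorname{im}\tau_q,\qquad M_q^\pm=M_q\cap W_q^\pm.
$$
Replacing $g$ by $t_q^kg$ replaces $M_q$ by $M_q^+\oplus q^kM_q^-$ and multiplies $|v|_g^2$ by $q^{-k}$. It changes no other localization, and none of the $\tau_\ell$. In particular, if $T_Sx\subseteq X_\epsilon$ and $q\in S$, then
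\begin{equation}\label{eq:short}
|v|_g^2\geq\epsilon q^k\quad\text{for all nonzero }v\in M\cap(M_q^\pm+q^kM_q),\ k\geq0.
\end{equation}
So $W_q^\pm$ then contains no nonzero rational vector.

Let $V_1\subseteq V$ have dimension $r\in\{1,2,3\}$. Decompose its primitive Pl\"ucker vector as $\sum\omega_j$ with $\omega_j\in\bigwedge^jW_q^-\otimes\bigwedge^{r-j}W_q^+$. Similarly, decompose a primitive quadratic form on $M$ as $\phi_0+\phi_1+\phi_2$, with $\phi_j$ of degree $j$ in the variables of $W_q^-$. Under $t_q^k$, the covolume of $V_1\cap M$ and the size of $\phi$ are multiplied by
\begin{equation}\label{eq:heights}
\max_jq^{k(j-r/2)}|\omega_j|_q\qquad\text{and}\qquad\max_jq^{k(1-j)}|\phi_j|_q
\end{equation}
respectively, where the norms are taken relative to $M_q$. We say $V_1$ is \textit{adapted at $q$} if $V_1\otimes\Q_q$ is the sum of a line in $W_q^+$ and a line in $W_q^-$. We say $\phi$ is \textit{adapted at $q$} if it vanishes on both $W_q^+$ and $W_q^-$. The factors \eqref{eq:heights} equal one in the adapted case. Otherwise they tend to infinity as $k\to+\infty$ or as $k\to-\infty$. ``Adapted'' alone means adapted at every $q\in S$.

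A \textit{pair} is a class of $(g,\phi)$ modulo $\R_{>0}$ and $G(\Q)$, where $\phi$ runs over the discrete set of nondegenerate rational quadratic forms up to scalars. The size and the $|\phi_j|_q$ are continuous functions of the pair. The pairs over $X_\epsilon$ of size at most $R$ form a compact set.

\begin{lemma}\label{lem:recur}
Let $\mu$ be a $T_S$-invariant probability measure. Suppose that, over a $T_S$-invariant set, we measurably attach to $g$ a proper nonzero subspace of $V$, or a quadratic form up to scalars. Suppose the choice is compatible with the actions of $\R_{>0}$ and $G(\Q)$, and is unchanged by $T_S$. Then it is adapted almost everywhere on that set.
\end{lemma}
\begin{proof}
The covolume, or the size, is a finite measurable function of $x$. By Poincar\'e recurrence it almost never tends to infinity along $t_q^kx$, in either direction.
\end{proof}

We also need Ratner's orbit closure theorem \cite{Ra}, \cite{MT}, in the arithmetic form given by Tomanov.

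\begin{theorem}[\cite{To}, Theorem 1]\label{thm:ratner}
Let $\mathbf G$ be a semisimple $\Q$-group, $\Gamma$ an arithmetic lattice in $\mathbf G(\R\times\Q_p)$, and $U\subseteq\mathbf G(\Q_p)$ a group generated by one-parameter unipotent subgroups. There are a connected $\Q$-subgroup $\mathbf L$ and a subgroup $L\supseteq U$ of finite index in $\mathbf L(\R\times\Q_p)$ such that $\overline{U\Gamma}=L\Gamma$.
\end{theorem}

\section*{Returns and unipotent invariance}

For a finite set $P\subseteq S$ and $m\geq1$, let
$$
L_m=\{\gamma\in\End(M):\gamma\tau_p-\tau_p\gamma\in p^m\End(M_p)\text{ for all }p\in P\},
$$
with the operator norm $\|\gamma\|$. We say that $x$ \textit{returns} if the following holds for every finite $P\subseteq S$, every rational $\eta>0$, and all large $m$. Put $y=\lceil e^{\eta m}\rceil$. For every $Q\subseteq S$ heavy at $y$, there are $q\in Q$, a sign, and $\gamma\in L_m$ with $\|\gamma\|\leq y^{25\kappa}$ and
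\begin{equation}\label{eq:return}
\gamma M_q=M_q^\pm+qM_q.
\end{equation}

Let $U_p^+$ and $U_p^-$ be the groups of lower and upper block unipotent matrices in $G(\Q_p)$, with $2\times2$ blocks. Each is a vector space $\Q_p^4$, and conjugation by $t_p$ multiplies $U_p^\pm$ by $p^{\mp1}$.

\begin{prop}\label{prop:dichotomy}
Let $\mu$ be a $T_S$-invariant probability measure on $X_\epsilon$. One of the following holds.
\begin{itemize}
\item[(R)] Almost every $x$ returns.
\item[(U)] For some $p\in S$ and some sign, there is a $T_S$-invariant measurable family of nonzero subspaces $U_x\subseteq U_p^\pm$, defined on an invariant set of positive measure, with $U_xx\subseteq\supp\mu$.
\end{itemize}
\end{prop}
\begin{proof}
Fix $P$ and put $T'=T_{S\setminus P}$. By the mean ergodic theorem, the averages over $T'x$ along a suitable F\o lner sequence converge for almost every $x$. The limit is the $T'$-ergodic component $\mu_x$. If $u$ commutes with $T'$ and $\mu_x$ exists, then $\mu_{ux}=u\mu_x$.

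Let $I_x$ be the stabilizer of $\mu_x$ in $U_p^\pm$, for $p\in P$, and let $U_x$ be the largest subspace in $I_x$. The group $I_x/U_x$ is compact, and $t_p$ multiplies its diameter by $p^{\pm1}$. By recurrence $I_x=U_x$ almost everywhere. Also $x\in\supp\mu_x\subseteq\supp\mu$ almost everywhere. So (U) holds unless, for every $P$, all these stabilizers are almost surely trivial. We assume they are and prove (R).

\textit{Step 1.} We claim that for each $\delta>0$ there is a set $X'$ of measure greater than $1-\delta$ with this property. For large $m$ and every measure $\nu$, the reduced representatives of the points $x\in X'$ with $\mu_x=\nu$ give at most $e^{\delta m}$ values of $(\tau_p\bmod p^m)_{p\in P}$.

It is enough to bound the number of values of $M_p^+$ modulo $p^m$ for one $p$. The plane $M_p^-$ is treated in the same way using $t_p^{-1}$, and the two planes determine $\tau_p$.

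By Lusin's theorem, take a compact set $\mc K$ of measure close to one on which $\mu_x$ is defined, is continuous, and has trivial stabilizer in $U_p^+$. Let $\mc U=\{u\in U_p^+:|u-1|_p=1\}$. No two points $x,ux\in\mc K$ with $u\in\mc U$ have the same component. By compactness there is a neighborhood $\mc N$ of $1$ in $G(\Ad)$ such that no two points $x,x'\in\mc K$ with $x'\in\mc N\mc Ux$ have the same component.

Divide the reduced representatives into finitely many small cells. Two in the same cell are related by $g'=bug$, where $u\in U_p^+$, $u\equiv1\bmod p$, and $b$ is close to $1$ with $b_p$ block upper triangular. If the cells are small, then $t_p^jbt_p^{-j}\in\mc N$ for all $j\geq0$. The two planes $M_p^+$ agree modulo $p^j$ exactly when $u\equiv1\bmod p^j$. If they agree modulo $p^j$ but not modulo $p^{j+1}$, then $t_p^jx'\in\mc N\mc Ut_p^jx$. When $\mu_x=\mu_{x'}$, one of $t_p^jx$ and $t_p^jx'$ must then lie outside $\mc K$.

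Fix $\nu$, the cell, and the set $E=\{0\leq j<m:t_p^jx\notin\mc K\}$. A plane modulo $p^j$ has $p^4$ lifts modulo $p^{j+1}$, and only one of them can occur when $j\notin E$. So there are at most $p^{4|E|}$ planes modulo $p^m$. Given $\delta'>0$, the maximal ergodic inequality gives $|E|\leq\delta'm$ for all $m$, outside a set of measure at most $(1-\mu(\mc K))/\delta'$. Choosing $\delta'$ small and then $\mc K$ large proves the claim.

\textit{Step 2.} For $q\in S\setminus P$, let $b_q,b_q'$ be independent random variables equal to $1$ with probability $1/q$ and to $0$ otherwise. Put $k_q=b_q-b_q'$ and
$$
t=\prod_{q\leq Y}t_q^{k_q},\qquad\hgt(t)=\prod_{q\leq Y}q^{|k_q|}.
$$
Rota's maximal inequality \cite{Ro} states that
$$
\Big\|\sup_Y|\mathbb Ef(tx)|\Big\|_{L^2(\mu)}\leq2\|f\|_{L^2(\mu)}.
$$
To recall the proof, let $\mc F_Y$ be the $\sigma$-algebra generated by the point $\prod_{q\leq Y}t_q^{b_q}x$ and the $b_q$ with $q>Y$. These decrease, and $\mathbb Ef(tx)$ is the expectation of $\mathbb E(f(x)\mid\mc F_Y)$ given $x$. Doob's inequality gives the bound.

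Apply this to the indicator of the complement of $X'$. Outside a set of $x$ of measure $64\delta$, we have $tx\in X'$ with probability at least $3/4$, for all $Y$. Fix such an $x$, suppose $\delta<\eta$, and take $Y=y^\kappa$ with $m$ large. Since $\mathbb E\log\hgt(t)\leq2\log Y$, with probability at least $1/2$ we have both $tx\in X'$ and $\hgt(t)\leq Y^8$. Call such $t$ good.

All the points $tx$ have the same component. Sort the good $t$ by the value of $(\tau_p\bmod p^m)_{p\in P}$ at the reduced representative of $tx$. There are at most $e^{\delta m}$ classes, and we choose one element from each. The chosen elements involve at most $8\kappa e^{\delta m}=o(y)$ primes greater than $y$. After removing these from $Q$, we still have $\sum_Q1/q\geq2$. The probability that $k_q=0$ for all the remaining $q$ is at most $e^{-2}<1/2$. So there are good $t,t'$ in one class and $q\in Q$ with $k_q=\pm1$ and $k_q'=0$.

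Matching the reduced bases gives $\gamma_0\in G(\Q)$ with $\gamma_0M(t'g)=M(tg)$. For $p\in P$ it preserves $M_p$ and commutes with $\tau_p$ modulo $p^m$. Its norm is $O(Y^8)$. Hence $\gamma=\hgt(t)\hgt(t')\gamma_0$ lies in $L_m$ and has norm $O(Y^{24})$. It satisfies \eqref{eq:return} if $k_q=-1$, and $\gamma/q\in L_m$ does so if $k_q=1$. Letting $\delta\to0$ finishes the proof.
\end{proof}

\section*{The algebra of returns}

In this section $x$ is a point that returns and satisfies $T_Sx\subseteq X_\epsilon$.

It is convenient to treat all $m$ at once. Choose a non-principal ultrafilter on the integers $m\geq1$. Statements about sequences, including $o(m)$, are meant along the ultrafilter. Let $\F$ be the field of classes of sequences of rationals whose numerators and denominators are at most $e^{o(m)}$ in absolute value. For nonempty $P$, define the $\F$-algebra
$$
\mc A=\{\gamma\in\End(V\otimes\F):|\gamma_m\tau_p-\tau_p\gamma_m|_p\leq p^{-m+o(m)}\text{ for }p\in P\}.
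$$
Every element of $\mc A$, multiplied by a suitable nonzero scalar, has $\gamma_m\in L_m$.

Let $\eta$ tend to zero slowly in the definition of returning. We obtain $\gamma\in\mc A$ and a sequence of primes $q\in S$ satisfying \eqref{eq:return}, with $q$ larger than any prescribed element of $\F$. We call $(\gamma,q)$ a \textit{return}. By (G1) we may require $(\Delta/q)=-1$ for one prescribed non-square $\Delta\in\F$. By (G2) we may instead require this for two prescribed constant non-squares. Note that $\operatorname{ord}_q\det\gamma=2$.

\begin{lemma}\label{lem:rank}
Every element of $\mc A$ has even rank.
\end{lemma}
\begin{proof}
Let $\gamma\in L_m$ have odd rank, and let $p\in P$. For $|k|\leq m$, $\gamma$ preserves the $\epsilon$-thick lattice $M(t_p^kg)$. So the covolume of $\gamma V\cap M(t_p^kg)$ lies between a positive constant and $O(\|\gamma\|^3)$. By \eqref{eq:heights} it grows by a factor of at least $p^{m/2}$ from $k=0$ to one of $k=\pm m$. Thus $\|\gamma\|$ is not $e^{o(m)}$.
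\end{proof}

\begin{lemma}\label{lem:exact}
If $\dim\mc A=4$ for every ultrafilter, then $\mc A=\mc A_0\otimes\F$, where $\mc A_0$ is the algebra of rational matrices commuting with $\tau_p$ for all $p\in P$.
\end{lemma}
\begin{proof}
Let $\lambda_j(m)$ be the successive minima of $L_m$. The dimension of $\mc A$ is the number of $j$ with $\lambda_j(m)\leq e^{o(m)}$. So, with ordinary limits, $\frac1m\log\lambda_4(m)\to0$ and $\liminf\frac1m\log\lambda_5(m)>0$. As $L_{m+1}\subseteq L_m$, the span of the first four minimal vectors is eventually constant. A fixed integral matrix $\gamma$ in this span has a multiple $k_m\gamma\in L_m$ with $0<k_m\leq e^{o(m)}$. Letting $m\to\infty$ gives $\gamma\in\mc A_0$.
\end{proof}

We say a point is \textit{Diophantine at $p$} if there is $c>0$ such that, for $P=\{p\}$ and all large $m$, no $\gamma\in L_m$ with $\|\gamma\|<e^{cm}$ has four distinct eigenvalues. Quaternion algebras below may be split.

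\begin{lemma}\label{lem:quaternion}
If $x$ is Diophantine at $p\in S$, then the rational matrices commuting with $\tau_p$ form a quaternion algebra.
\end{lemma}
\begin{proof}
Take $P=\{p\}$ and any ultrafilter. No element of $\mc A$ has four distinct eigenvalues. We first show that $\mc A$ contains a quaternion algebra.

Suppose $\mc A$ has no idempotent other than $0$ and $1$. Its quotient by the radical is a division algebra $\mc E$, and every composition factor of $V\otimes\F$ is isomorphic to $\mc E$. So $\dim\mc E$ is $1$, $2$ or $4$. In the first case, determinants in $\mc A$ are fourth powers. In the second, $\mc E=\F(\sqrt\Delta)$ and they have the form $(a^2-\Delta b^2)^2$. Both contradict $\operatorname{ord}_q\det\gamma=2$, for a return chosen in the second case with $(\Delta/q)=-1$. In the third case $V\otimes\F$ is simple, so $\mc A=\mc E$. This is not a quartic field, so it is a quaternion algebra.

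Otherwise an idempotent splits $V\otimes\F$ into $V_1\oplus V_2$, and both are planes by Lemma \ref{lem:rank}. A nonzero map in $\mc A$ from one plane to the other has rank two. Its inverse also commutes with $\tau_p$ up to $p^{-m+o(m)}$, and the two generate $\Mat_2(\F)$. Suppose there is no such map. Then $\mc A=\mc A_1\times\mc A_2$, and by Lemma \ref{lem:rank} each $\mc A_i$ is a field of degree at most two. They are not both quadratic, as we could then find four distinct eigenvalues. Say $\mc A_1=\F$. Take a return $\gamma=(\gamma_1,\gamma_2)$ with $q$ so large that the idempotent is integral at $q$ and each $V_i$ has a nonzero integral vector with $|v|_g^2<\epsilon q$. Since $\det\gamma_1$ is a square, one of the $\gamma_i$ is invertible at $q$. Then $V_i\cap M\subseteq\gamma M_q$, contrary to \eqref{eq:short}.

So $\mc A$ contains a quaternion algebra $\mc B$. Then $\End(V\otimes\F)=\mc B\otimes\mc B^{op}$, and $\mc A=\mc B\otimes\mc C$ for a subalgebra $\mc C\subseteq\mc B^{op}$. A non-scalar semisimple element of $\mc C$, added to a suitable element of $\mc B$, would have four distinct eigenvalues. A nonzero nilpotent element of $\mc C$ would force $\mc B$ to split and would give an element of rank one. Hence $\mc A=\mc B$, and Lemma \ref{lem:exact} applies.
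\end{proof}

Now suppose a point of $X$ has a nondegenerate adapted form $\phi$. This form is split at every $q\in S$, so its determinant is a square by (G1). We can therefore identify $V$ with a quaternion algebra $\mc B$ over $\Q$ so that $\phi$ is proportional to the reduced norm. The totally isotropic planes of $\mc B\otimes\Q_q\cong\Mat_2(\Q_q)$ are its proper nonzero left and right ideals, and complementary planes are of the same kind. Thus $\tau_q$ is left or right multiplication by an idempotent. We call $q$ a \textit{left} or \textit{right} prime accordingly.

\begin{lemma}\label{lem:noreturn}
A point $x$ that returns and satisfies $T_Sx\subseteq X_\epsilon$ has no nondegenerate adapted form.
\end{lemma}
\begin{proof}
Suppose it has one. Let $P$ contain one prime of each kind that occurs in $S$. In $\mc B\otimes\mc B^{op}\otimes\F$ we have $\mc A=\mc C_1\otimes\mc C_2$. Here $\mc C_1$ consists of the elements of $\mc B\otimes\F$ that approximately commute with $\tau_p$ for the left prime $p\in P$, and is the whole algebra if there is no left prime. The algebra $\mc C_2$ is defined likewise. If there is a left prime, a commutator in $\mc C_1$ has height $e^{o(m)}$ and $p$-adic norm at most $p^{-m+o(m)}$, so it vanishes. Thus $\mc C_1$ is commutative, of dimension at most two.

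We claim that if $(\gamma,q)$ is a return with $q$ a large enough left prime, then $\mc C_1$ is a quadratic field $\F(\sqrt\Delta)$ and $(\Delta/q)\neq-1$. For large $q$ we have $M_q\cong\Mat_2(\Z_q)$. By \eqref{eq:return}, the image of $\gamma$ modulo $q$ consists of the matrices whose columns lie in some line $l\subseteq(\Z/q)^2$. Any $q$-integral left multiplication commuting with $\gamma$ preserves $l$. This rules out $\mc C_1=\F$. If $\mc C_1$ contains a zero divisor $b$, scaled so that $b,\bar b\in M$, then $l$ is the image or the kernel of $b$ modulo $q$. Then $b$ or $\bar b$ lies in $\gamma M_q$, contrary to \eqref{eq:short}. So $\mc C_1=\F(\sqrt\Delta)$, and $\sqrt\Delta$ has an eigenline modulo $q$. This proves the claim. The same holds for right primes and $\mc C_2$.

If at most one $\mc C_i$ is a quadratic field, a return with $q$ inert in that field, if there is one, contradicts the claim. So both are quadratic fields, for every ultrafilter. By Lemma \ref{lem:exact} they are generated by square roots of constants $\Delta_1,\Delta_2$. A return with $(\Delta_1/q)=(\Delta_2/q)=-1$ again contradicts the claim.
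\end{proof}

\section*{Rigidity of deep lattices}

We write $\mc B^1$ for the norm one group of a quaternion algebra $\mc B$, acting on $\mc B$ by left multiplication.

\begin{prop}\label{prop:orbit}
Let $\mc Y$ be a nonempty compact $T_S$-invariant set of adapted pairs, with projection $\Omega\subseteq X$. There are $(g,\phi)\in\mc Y$ and an identification of $V$ with a quaternion division algebra $\mc B$, such that $\phi$ is proportional to the reduced norm and the image of $g\mc B^1(\Ad)$ lies in $\Omega$.
\end{prop}
\begin{proof}
The set $\Omega$ carries an invariant measure, and no point of it returns, by Lemma \ref{lem:noreturn}. By Proposition \ref{prop:dichotomy}, $Ux\subseteq\Omega$ for some $x$ and some line $U\subseteq U_p^\pm$. There are only countably many rational forms. So after moving $x$ along its $U$-orbit, we find $\phi$ and $1\neq u\in U$ with $(g,\phi)$ and $(ug,\phi)$ both in $\mc Y$. Identify $V$ with $\mc B$ as above. Composing with the conjugation of $\mc B$ if necessary, we may assume $p$ is a left prime.

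Say the sign is $+$. Then $\nu=g_p^{-1}(u-1)g_p$ maps $W_p^+$ into $W_p^-$ and kills $W_p^-$. The form $\phi$ vanishes on $W_p^\pm$ and on $(1-\nu)W_p^+$. Hence $\nu$ lies in the Lie algebra of $SO(\phi)$, so it is the sum of a left and a right multiplication. Since $\nu=[\tau_p,\nu]$, it is a left multiplication. Its image is then all of $W_p^-$, so by \eqref{eq:short} it is not proportional to a rational map. Thus $U'=g_p^{-1}Ug_p$ lies in $\mc B^1(\Q_p)$ and in no proper connected $\Q$-subgroup of $\mc B^1$.

The group $\mc B^1(\R\times\Q_p)$ has no proper subgroup of finite index. By Theorem \ref{thm:ratner}, $U'\Gamma$ is dense in it for every congruence lattice $\Gamma$. By strong approximation, $U'\mc B^1(\Q)$ is dense in $\mc B^1(\Ad)$. This gives the inclusion. Finally, $\mc B$ is not split, since otherwise $\mc B^1(\R)$ would make a vector of $M$ arbitrarily short.
\end{proof}

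\begin{lemma}\label{lem:values}
Let $V=\mc B$, let $\phi$ be a nonzero rational multiple of the reduced norm, and suppose the image of $g\mc B^1(\Ad)$ lies in $X_\epsilon$. Let $r\in\Q^\times$ be a value of $\phi$ on $M_\ell$ for every prime $\ell$. Then $|v|_g^2\geq\epsilon$ for every $v\in V\otimes\R$ with $\phi(v)=r$.
\end{lemma}
\begin{proof}
Let $r=\phi(v_\ell)$ with $v_\ell\in M_\ell$. By the Hasse--Minkowski theorem, $r=\phi(b)$ for some $b\in\mc B$. Put $u_\ell=v_\ell b^{-1}$ and $u_\infty=vb^{-1}$. Then $u\in\mc B^1(\Ad)$, $b\in M(gu)$, and $|b|_{gu}=|v|_g$.
\end{proof}

We now turn to the lattices $\Lambda_i$ of Theorem \ref{thm:rigid}. Identify $\Lambda_i$ with $\Z^4$, so that $K_i\subseteq\End(V)$. Choose $g_i\in G(\R)\times G(\widehat\Z)$ whose real component is the embedding of $\Lambda_i$ in $\CC^2=\R^4$, and for which $W_q^\pm$ are the eigenspaces of $K_i$ at every split prime $q$. Let $\mc P_i\subseteq X$ be the image of $g_i\Ad_{K_i}^\times$, and let $\mu_i$ be the image of the Haar probability measure of the compact group $\Ad_{K_i}^\times/\R_{>0}K_i^\times$. The lattices of the points of $\mc P_i$ are the twists $\fa\Lambda_i$, and the class of $\fa$ is uniformly distributed. So $\mc P_i\subseteq X_\epsilon$. Both $\mc P_i$ and $\mu_i$ are invariant under $t_q$ for every split $q$.

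A quadratic form $\phi$ is Hermitian for $K_i$ when $\phi(\alpha v)=N(\alpha)\phi(v)$ for all $\alpha\in K_i$. For any one split prime $q$, this is equivalent to being adapted at $q$. The size of a Hermitian form is constant on $\mc P_i$: its primitive multiple and the squared lengths are both divided by $N\fa$ on $\fa\Lambda_i$.

Pass to a subsequence with $\mu_i\to\mu$. Let $\Omega$ be the set of all limit points of sequences $x_i\in\mc P_i$. Then $\mu$ and $\Omega$ are $T_S$-invariant, and $\supp\mu\subseteq\Omega\subseteq X_\epsilon$.

\begin{lemma}\label{lem:dioph}
Let $p\in S$. The points Diophantine at $p$ have positive $\mu$-measure.
\end{lemma}
\begin{proof}
In this proof $C$ and implied constants depend only on $\epsilon$ and $p$. Let $c>0$ be small. Let $O_m$ be the open set of points having some $\gamma\in L_m$ with $\|\gamma\|<e^{cm}$ and distinct eigenvalues.

For reduced points of $O_m\cap X_\epsilon$, there are at most $Ce^{Ccm}$ values of $\tau_p$ modulo $p^m$. Indeed, there are $O(e^{16cm})$ choices of $\gamma$. The discriminant of $\gamma$ is a nonzero integer of absolute value $O(e^{12cm})$. This bounds the $p$-adic norms of the four spectral projections of $\gamma$ and of the inverse differences of its eigenvalues. An idempotent commuting with $\gamma$ modulo $p^m$ is therefore within $Ce^{Ccm}p^{-m}$ of one of the $16$ sums of these projections. The sublattice $M(t_p^mg)\subseteq\Z^4$ is determined by $\tau_p$ modulo $p^m$, and it has $O(1)$ possible reduced bases. So there are at most $Ce^{Ccm}$ possible matrices passing from the reduced basis of $x$ to that of $t_p^mx$.

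Suppose the lemma is false. Then almost every point lies in infinitely many $O_m$. Given $m_0\geq2$, there is $m_1$ such that the open set $O=\bigcup_{m_0\leq m\leq m_1}O_m$ has $\mu_i(O)>1-c$ for all large $i$. Let $k=\lceil2\log_pD_i\rceil$. For a set of $x\in\mc P_i$ of measure at least $1/2$, we have $t_p^jx\in O$ for all but $2ck$ of the $j\in[0,k)$.

Follow such an orbit from $j=0$ until $j\geq k$, taking a step of length $m$ at a point of $O_m\subseteq O$ and a step of length one outside $O$. There are at most $s=2ck+k/m_0+1$ steps. The step lengths and the changes of basis determine $M(t_p^kg)\subseteq\Z^4$. So the number of these sublattices is at most
$$
\sum_{j\leq s}\binom{k+m_1}{j}C^je^{Cc(k+m_1)}\leq D_i^{1/4},
$$
if $c$ is small, $m_0$ is large, and then $i$ is large.

On the other hand, let $J\in\Mat_4(\Z)$ be multiplication by $\sqrt{-D_i}$ in the reduced basis of $x$. Its entries are $O(\sqrt{D_i})$, and it acts on $W_p^+$ by a scalar independent of $x\in\mc P_i$. If two points give the same sublattice $M(t_p^kg)$, then $J-J'$ maps it into $p^k\Z^4$. The sublattice has a basis of standard length $O(p^{k/2})$, whose images have length $O(D_i^{3/2})<p^k$. Hence $J=J'$. The matrix $J$ determines the module $\fa\oplus\fa$, and so the class of $\fa^2$. By genus theory and Siegel's lower bound for the class number, each $J$ accounts for measure at most $D_i^{-1/2+o(1)}$. So $D_i^{1/4}$ sublattices cannot account for measure $1/2$.
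\end{proof}

\begin{prop}\label{prop:adapted}
Some point of $\supp\mu$ has a nondegenerate adapted form.
\end{prop}
\begin{proof}
Suppose first that (R) holds in Proposition \ref{prop:dichotomy}, and fix $p\in S$. By Lemmas \ref{lem:quaternion} and \ref{lem:dioph}, the rational commutant of $\tau_p$ is a quaternion algebra on an invariant set of positive measure. Its norm one group preserves a unique quadratic form up to scalars, and this form is nondegenerate. Lemma \ref{lem:recur} shows that it is adapted.

Now suppose (U) holds. Let $\mathbf H$ be the smallest $\Q$-subgroup of $SL_4$ whose $\Q_p$-points contain $g_p^{-1}U_xg_p$. It is unchanged by $T_S$. By minimality it is connected and has no nontrivial torus quotient. By Theorem \ref{thm:ratner}, the lattice $M$ stays $\epsilon$-thick when moved by $\mathbf H(\R)^0$. So $\mathbf H$ contains no nontrivial $\Q$-split torus.

We show that $\mathbf H$ is almost surely semisimple. If not, apply Lemma \ref{lem:recur} to the fixed space of its unipotent radical. We get a point of $\supp\mu$ with an adapted plane $V_1$. The lattices $V_1\cap M(tg)$, $t\in T_S$, have constant area and no short vectors. Give $V_1\oplus V_1$ the direct sum of two copies of the lattice, the norm and the $\tau_q$. This defines a point of $X$ with bounded $T_S$-orbit, at which the isotropic form $(v,w)\mapsto v\wedge w$ is adapted. The orbit closure of this pair is compact and consists of isotropic adapted pairs. This contradicts Proposition \ref{prop:orbit}.

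Over $\overline\Q$, the nontrivial connected semisimple subgroups of $SL_4$ are
$$
SL_4,\quad Sp_4,\quad SL_3,\quad SL_2\times1,\quad SL_2\times SL_2,\quad\operatorname{Sym}^3SL_2,\quad SO_3,\quad SO_4,\quad SL_2\otimes1.
$$
A $\Q$-subgroup of one of the first six types contains a nontrivial split torus. For the first four, the invariant alternating form or decomposition is rational. In the fifth case the group is $SL_2$ over its commutant, a quadratic \'etale algebra. In the sixth it preserves a twisted cubic defined over $\Q$, which has genus zero and odd degree, hence a rational point. The type $SO_3$ is excluded because its Lie algebra has no nonzero element of square zero. Each of the last two types preserves a unique quadratic form up to scalars, which is rational and nondegenerate. Lemma \ref{lem:recur} shows that it is adapted.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
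(a) Let $(g,\phi)$ be given by Proposition \ref{prop:adapted}. Along a subsequence, there are representatives $g_i'\to g$ of points of $\mc P_i$. The pairs $(g_i',\phi)$ have size at most some $R$. It suffices to show that $\phi$ is Hermitian for the action of $K_i$ attached to $g_i'$, for all large $i$.

Suppose not, and fix $q\in S$. Along a further subsequence, $\phi$ is not adapted at $q$ for $g_i'$. By symmetry we may assume $\phi_0\neq0$, say $|\phi_0|_q=q^{-k_i}$. For large $i$ we have $|\phi_1|_q=1$, because the limit is adapted. By \eqref{eq:heights}, the pair $(t_q^{k_i}g_i',\phi)$ still has size at most $R$, and it has $|\phi_0|_q=1$. At every other prime of $S$, the norms of $\phi_0$ and $\phi_2$ are unchanged and tend to zero.

Let $\mc Y$ be the set of pairs over $\Omega$ that have size at most $R$, are adapted at all primes of $S\setminus\{q\}$, and have $|\phi_0|_q=1$. We have just shown that $\mc Y$ is nonempty. It is compact and invariant under $T_{S\setminus\{q\}}$. Apply Proposition \ref{prop:orbit} with the generic set $S\setminus\{q\}$, and call the resulting pair $(g,\phi)$ again. Since $\Omega$ is also invariant under $t_q$, the image of $t_q^kg\mc B^1(\Ad)$ lies in $X_\epsilon$ for all $k$.

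Choose $w\in M_q^+$ with $\phi(w)\neq0$. Choose $v\in M$ so close to $w$ that $\phi(v)/\phi(w)$ is the square of a $q$-adic unit. Then $r=\phi(v)$ is a value of $\phi$ on $M_q^+$, and so on every localization of $M(t_q^kg)$. Lemma \ref{lem:values} gives $q^{-k}|v|_g^2\geq\epsilon$ for all $k$, which is absurd.

(b) By Lemma \ref{lem:unique}, the $H_i$ are nondegenerate for large $i$. Pass to a subsequence along which their sizes tend to the upper limit $\sigma$. Let $\mc Y$ be the set of limit points of pairs formed by $H_i$ and points of $\mc P_i$. Proposition \ref{prop:orbit} gives $(g,\phi)\in\mc Y$, of size $\sigma$. Scale $\phi$ to be primitive on $M=M(g)$. For infinitely many $i$, the lattice $M$ is a module over the integers of $K_i$, and $\phi$ is Hermitian for this structure.

Given a prime $\ell$, choose such an $i$ with $D_i\neq\ell$. The form $\phi$ takes a unit value on $M_\ell$, and every unit of $\Z_\ell$ is the norm of an integer of $K_i\otimes\Q_\ell$. So $\phi$ takes both values $\pm1$ on $M_\ell$. There is a real vector $v$ with $\phi(v)=\pm1$ and $|v|_g^2=1/\sigma$. Lemma \ref{lem:values} gives $1/\sigma\geq\epsilon$.
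\end{proof}

\section*{The worst approximable numbers and the Hurwitz constant}

\begin{theorem}\label{thm:circles}
Let $K_i$ be a generic sequence and let $\epsilon>0$. There is $n_0$ such that, for all large $i$, every $z$ with $c_{K_i}(z)\geq\epsilon\sqrt{D_i}$ lies on $Z(H)$ for a primitive anisotropic Hermitian form $H$ with $0<n(H)\leq n_0$.
\end{theorem}
\begin{proof}
There is $R$ such that, for all large $i$, every $\epsilon$-deep lattice over $K_i$ carries a primitive Hermitian form of size at most $R$. Otherwise some subsequence would contradict Theorem \ref{thm:rigid}(a).

Fix a large $i$ and such a $z$. By Lemma \ref{lem:dani}, for all large $s$ the lattice $\Lambda_{z,s}$ is $\epsilon$-deep, so it carries such a form $H_s$. This form has size at most $4R$ on $\Lambda_{z,s'}$ for $s\leq s'\leq2s$. By Lemma \ref{lem:unique} it is anisotropic and equals $\pm H_{s'}$. So a single form $H$ has size at most $R$ for all large $s$. Lemma \ref{lem:dani} gives $H(z,1)=0$ and $n(H)\leq4R^2$.
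\end{proof}

Below we use a standard fact: given countably many sets of density zero, there is one set of density zero containing all but finitely many elements of each.

\begin{theorem}\label{thm:primes}
There is a set $\mc D$ of density one in the primes $D\equiv3\bmod4$ such that the following hold for every $\epsilon\in(0,1)$ and all large $D\in\mc D$.
\begin{itemize}
\item[(i)] Every $z$ with $c_K(z)\geq\epsilon\sqrt D$ lies on $Z(H)$ for a primitive anisotropic form $H$ with $0<n(H)\leq\epsilon^{-2}$.
\item[(ii)] For every primitive anisotropic $H$ with $0<n(H)\leq\epsilon^{-2}$ and every $z\in Z(H)$,
$$
\sqrt{\frac D{4n(H)}}\leq c_K(z)\leq(1+\epsilon)\sqrt{\frac D{4n(H)}}.
$$
\end{itemize}
\end{theorem}
\begin{proof}
The lower bound in (ii) is Lemma \ref{lem:liouville}. Consider a generic sequence of prime discriminants, and fix $n$ and $\delta>0$. Suppose that for infinitely many $i$ there are primitive anisotropic $H_i$ with $n(H_i)=n$ and points $z_i\in Z(H_i)$ with $c_{K_i}(z_i)>(1+\delta)\sqrt{D_i/(4n)}$. By Lemma \ref{lem:dani} we can choose $s_i$ so that $\Lambda_{z_i,s_i}$ is $\frac{2(1+\delta)}{\sqrt n}$-deep and the size of $H_i$ on it tends to $\sqrt n/2$. This contradicts Theorem \ref{thm:rigid}(b).

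So (ii) holds for large $i$. The case $\delta=1$, together with Theorem \ref{thm:circles}, gives (i) for large $i$. By Proposition \ref{prop:generic}, for each $\epsilon$ the primes where (i) or (ii) fails have density zero. It remains to combine these sets for $\epsilon=1/2,1/3,\ldots$, noting that (i) and (ii) together for one value of $\epsilon$ imply both for all larger values.
\end{proof}

It is easy to list the discriminants of these circles. Let $D\equiv3\bmod4$ be prime and suppose $D\nmid n$. If $n=n(H)$, then $n\equiv|\beta|^2$ is a square modulo $D$. Conversely, if $x^2\equiv n\bmod D$ with $x\in\Z$, then
\begin{equation}\label{eq:example}
H(a,b)=\left|a-\frac{xb}{\sqrt{-D}}\right|^2-\frac nD|b|^2
\end{equation}
is primitive with $n(H)=n$. A prime is inert in $K$ exactly when it is a non-residue modulo $D$. So a positive residue $n$ has an even number of inert prime factors of odd multiplicity. By Hasse's norm theorem, $n$ is a norm exactly when it has none. The least positive residue that is not a norm is therefore $\ell_1\ell_2$, where $\ell_1<\ell_2$ are the two least prime non-residues.

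\begin{cor}\label{cor:hurwitz}
Along a set of density one in the primes $D\equiv3\bmod4$, we have $C_K\sim\sqrt{D/(4\ell_1\ell_2)}$.
\end{cor}
\begin{proof}
Theorem \ref{thm:primes} gives this for the $D\in\mc D$ with $\ell_1\ell_2\leq R$, for any fixed $R$. The density of these primes tends to one as $R\to\infty$. So for each $\delta>0$, the ratio of the two sides is within $\delta$ of one outside a set of density zero.
\end{proof}

When $D$ has many prime factors there are usually no circles of small discriminant, and the Hurwitz constant drops.

\begin{cor}\label{cor:all}
Along a set of density one in all imaginary quadratic fields, $C_K=o(\sqrt D)$.
\end{cor}
\begin{proof}
If $H$ is anisotropic and indefinite, then $n(H)$ is a positive non-square that is a square modulo every odd prime dividing $D$. For a fixed non-square $n$, the $D$ with this property have density zero. Suppose $C_K>\epsilon\sqrt D$ on a set of positive upper density. After removing a set of density zero, each $n$ occurs for only finitely many fields in it. A generic sequence in what remains contradicts Theorem \ref{thm:circles}.
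\end{proof}

The \textit{projective Hermite constant} of $K$ is
$$
\gamma_K=\sup_{g\in SL_2(\CC)}\ \min_{(a,b)\in\mc O^2\setminus\{0\}}\frac{|g(a,b)|^2}{N(a,b)}.
$$
It measures the greatest distance from a point of the Bianchi orbifold to the cusps. It is at most $\sqrt{D/2}$ and has been computed for small fields; see \cite{CIL}.

\begin{cor}\label{cor:hermite}
Along a set of density one in the primes $D\equiv3\bmod4$, we have $\gamma_K\sim\sqrt{D/\ell_1}$.
\end{cor}
\begin{proof}
Since $-1$ is a non-residue, we may take $n=-\ell_1$ in \eqref{eq:example}. This form is positive definite, and Lemma \ref{lem:liouville} gives $\gamma_K\geq\sqrt{D/\ell_1}$. Suppose $\gamma_K>(1+\delta)\sqrt{D/\ell_1}$ on a set of positive upper density. Then this holds along a generic sequence with $\ell_1$ fixed, and by \eqref{eq:deep} there are $\frac{2(1+\delta)}{\sqrt{\ell_1}}$-deep lattices along it. Theorem \ref{thm:rigid} and Lemma \ref{lem:unique} give anisotropic forms with $0<|n(H)|<\ell_1$. Such an $n(H)$ is a residue with no inert prime factor, so it is positive and a norm. This is a contradiction.
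\end{proof}

\section*{Examples of worst approximable algebraic numbers}

For prime $D$, choose $x\in\Z$ with $x^2\equiv\ell_1\ell_2\bmod D$. The circle of the form \eqref{eq:example} consists of the numbers
\begin{equation}\label{eq:worst}
z=\frac{x+w\sqrt{\ell_1\ell_2}}{\sqrt{-D}},\qquad|w|=1.
\end{equation}
Taking $w$ to be a root of unity gives algebraic numbers of arbitrarily large degree.

\begin{cor}\label{cor:algebraic}
Along a set of density one in the primes $D\equiv3\bmod4$, the numbers \eqref{eq:worst} satisfy $c_K(z)\sim C_K$ uniformly in $w$. Along the same set, $c_K(z)=o(\sqrt D)$ uniformly over all algebraic $z\notin K$ of odd degree over $K$.
\end{cor}
\begin{proof}
The first claim follows from Lemma \ref{lem:liouville} and Corollary \ref{cor:hurwitz}. For the second, let $z\in Z(H)$ be algebraic, with $H$ anisotropic. Then $\bar z\in K(z)$, so $K(z)=KE$ for a real field $E$ with $[E:\Q]=[K(z):K]$. As a rational quadratic form in four variables, $H$ becomes isotropic over $E$. By Springer's theorem $[E:\Q]$ is even. Now apply Theorem \ref{thm:primes}(i).
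\end{proof}

For example, if $D\equiv19\bmod24$ then $\ell_1\ell_2=6$. For almost all such primes, $C_K\sim\sqrt{D/24}$.

\section*{Appendix: Existence of generic sequences}

\begin{proof}[Proof of Proposition \ref{prop:generic}]
Let $\chi=(4\Delta/\cdot)$, where $\Delta$ is a non-square with $|\Delta|\leq y$. For $1<s\leq2$ we have $-L'(s,\chi)/L(s,\chi)\leq C\log y$ with $C$ absolute (\cite{Da}, \S14). Integrate this from $1+1/(\kappa\log y)$ to $1+1/\log y$, and use
$$
\log L(1+1/\log Y,\chi)=\sum_{q\leq Y}\frac{\chi(q)}q+O(1).
$$
We find that $\sum_{y<q\leq y^\kappa}\chi(q)/q$ is bounded above by an absolute constant. So the sum of $1/q$ over the primes in $(y,y^\kappa]$ with $\chi(q)=-1$ is at least $\frac12\log\kappa-O(1)$. For fixed $\Delta_1,\Delta_2$, the sum over the primes where both characters are $-1$ is at least $\frac14\log\kappa-o(1)$, by Mertens' theorem in progressions. Fix $\kappa$ so that all these sums are at least $12$ for large $y$.

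Let $S$ be a random set containing each prime independently with probability at least $1/3$. Restricted to $S$, each sum has mean at least $4$. By Hoeffding's inequality it is less than $3$ with probability at most $e^{-2y}$. There are at most $2y$ values of $\Delta$ in (G1) and countably many pairs in (G2). By the Borel--Cantelli lemma, $S$ is almost surely generic.

In either family of fields, the set of split primes is asymptotically distributed like such an $S$. The probabilities are $1/2$ for prime discriminants and $q/(2q+2)$ for all discriminants. Given a set of fields of positive upper density, consider the closure of their sets of split primes in the product topology. Its probability is at least that upper density, so it contains a generic set $S$. Any sequence of these fields whose sets of split primes converge to $S$ is generic.
\end{proof}

\end{document}
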